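\documentclass[11pt,a4paper]{article}
\usepackage[a4paper,hmargin=2.8cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\bR}{\mathbb R}
\newcommand{\bE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\cro}{\operatorname{cr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\h}{\mathfrak h}
\newcommand{\hp}{\hat p}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\tn}[1]{\|#1\|_{\mathrm{tr}}}
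\newcommand{\hs}[1]{\|#1\|_{\mathrm{HS}}}

\title{Mean-field Evolution of Pure and Mixed Fermionic States\\ with Coulomb Interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $N$ fermions in three dimensions in the mean-field regime, with Planck constant $N^{-1/3}$. They interact through the Coulomb potential, repulsive or attractive, without any cutoff. For initial states close to a pure or mixed quasi-free state with a semiclassical structure and a decaying momentum distribution, we prove that the reduced density matrices follow the time-dependent Hartree-Fock equation in trace norm. The result holds on every bounded time interval, with an algebraic rate, and all hypotheses concern the initial data. We also derive the Vlasov-Poisson equation, for states that need not be quasi-free. For rapidly decaying data, the exponent in this second limit is optimal up to an arbitrarily small loss.
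\end{abstract}

\section{Introduction}

Consider $N$ fermions in a region of $\bR^3$ with volume of order one. The Pauli principle forces their momenta to be of order $N^{1/3}$. If the interaction is scaled to match the kinetic energy, and the unit of time is the time needed to cross the region, the Schr\"odinger equation becomes
\begin{equation}\label{eq:schr}
i\eps\partial_t\psi_{N,t}=\Big[\sum_{j=1}^N-\eps^2\Delta_{x_j}+\frac1N\sum_{i<j}V(x_i-x_j)\Big]\psi_{N,t},\qquad \eps=N^{-1/3}.
\end{equation}
The mean-field limit is thus tied to a semiclassical limit. The interaction of main physical interest is
\begin{equation}\label{eq:V}
V(x)=\frac{\kappa}{|x|},\qquad \kappa\in\bR .
\end{equation}

\medskip

Natural initial data are the equilibria of a trapped gas. They are modelled by Slater determinants at zero temperature and by mixed quasi-free states at positive temperature. Such a state is determined by its one-particle density $\omega_N$, which typically obeys the semiclassical bounds
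\begin{equation}\label{eq:semi}
\tn{[x,\omega_N]}+\tn{[\eps\nabla,\omega_N]}\le AN\eps .
\end{equation}
One expects the state to stay approximately quasi-free, with a one-particle density solving the Hartree-Fock equation
\begin{equation}\label{eq:HF}
i\eps\partial_t\omega_{N,t}=\big[-\eps^2\Delta+V*\rho_t-X_t,\ \omega_{N,t}\big].
\end{equation}
Here $\rho_t(x)=N^{-1}\omega_{N,t}(x,x)$ and $X_t(x,y)=N^{-1}V(x-y)\omega_{N,t}(x,y)$. On macroscopic scales one expects the Vlasov equation
\begin{equation}\label{eq:VP}
\partial_tf_t+2p\cdot\nabla_qf_t+E_t\cdot\nabla_pf_t=0,\qquad E_t=-\nabla V*\rho_{f_t},
\end{equation}
where $\rho_{f_t}$ is the spatial marginal of $f_t$. For the potential \eqref{eq:V}, this is the Vlasov-Poisson equation.

\medskip

For regular potentials, both expectations have been confirmed. The Vlasov equation was derived in \cite{NS,Sp}, and later through a hierarchy for Husimi functions in \cite{CLL1,CS}. The approximation \eqref{eq:HF} was obtained for analytic potentials and short times in \cite{EESY}, and for all times and Slater determinants in \cite{BPS}. Benedikter, Jak\v si\'c, Porta, Saffirio and Schlein \cite{BJPSS} extended it to mixed quasi-free states. They assume $\int(1+|p|)^2|\widehat V(p)|dp<\infty$ and prove that the one-particle reduced density satisfies $\tn{\gamma_{N,t}-\omega_{N,t}}\le C(t)N^{1/2}$. The trivial bound is of order $N$.

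\medskip

Singular potentials have been harder. The Coulomb case has been treated in scalings different from \eqref{eq:schr}; see \cite{FK,BBPPT,PP}. In the scaling \eqref{eq:schr}, Porta, Rademacher, Saffirio and Schlein \cite{PRSS} proved a conditional result for Slater determinants (see also \cite{Sa}). It assumes commutator bounds on the Hartree-Fock solution at all times, which were verified only for translation invariant states. Chong, Lafleche and Saffirio \cite{CLS} considered regular mixed states and $V=\pm|x|^{-a}$. They reach times of order one for $a<1/2$. For $1/2\le a\le1$ they need either a time interval that shrinks as $N\to\infty$ or an $N$-dependent cutoff. A cutoff is also used in \cite{CLL2}. The step from the mean-field equations to Vlasov-Poisson is better understood \cite{LPa,LS}. For classical particles, Vlasov-Poisson has been derived with a cutoff \cite{LaPi} and in two dimensions \cite{DJ}, and sub-Coulomb forces with a vanishing noise are treated in \cite{NN}. The classical three-dimensional Coulomb problem is open.

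\medskip

In this paper we extend the convergence proved in \cite{BJPSS} to the Coulomb potential, for both signs of $\kappa$ and for all times. We assume \eqref{eq:semi} and polynomial decay of $\omega_N$, at time zero only. Pure and mixed states are treated together. For quasi-free initial data the result gives
\[
\sup_{0\le t\le T}\tn{\gamma_{N,t}-\omega_{N,t}}\le C_T\,N^{1-1/32}.
\]
We also prove trace norm convergence of all higher reduced densities, and we derive the Vlasov-Poisson equation. To our knowledge, these are the first derivations of \eqref{eq:HF} and \eqref{eq:VP} from \eqref{eq:schr}, with the potential \eqref{eq:V} and on times of order one, that need no cutoff and no unproved assumption on the solution. The rate above is much slower than the one in \cite{BJPSS} for regular potentials, and we do not expect it to be optimal. The decay assumption, which \cite{BJPSS} does not need, places the data in a class where Vlasov-Poisson is known to be well posed.

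\medskip

The proof does not use the fluctuation dynamics of \cite{BPS,BJPSS,CLS}. Its starting point is that the Pauli principle bounds the phase-space density of every fermionic state, however correlated. We show that it also bounds the singular part of the current in the evolution equation for the many-body Husimi function. This lets us represent the quantum evolution by random classical trajectories that nearly solve Newton's equations and nearly never cluster. Such trajectories stay close to the Vlasov flow. Conservation of entropy then turns weak convergence into convergence in trace norm.

Several ingredients are borrowed. Pauli bounds for Husimi functions are used in \cite{FLS,CLL1}, and their probabilistic form in \cite{GR}. The trajectories come from Ambrosio's superposition principle \cite{AC}. The stability estimate is a weak-strong relative of Loeper's \cite{Lo}, with the logarithmic weight of \cite{LaPi} (see also \cite{HM,Ia}). The entropic measure of correlations is the nonfreeness of \cite{GM}.

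\section{Fock space, Husimi measures and main results}

From now on $V$ is given by \eqref{eq:V}. We write $\hp=-i\eps\nabla$ and $\langle p\rangle=(1+|p|^2)^{1/2}$.

\medskip

{\it Fock space.} Let $\h=L^2(\bR^3)$ and $\cF=\bigoplus_{n\ge0}L^2_a(\bR^{3n})$. We denote by $a^*(f),a(f)$ the creation and annihilation operators, so that $\|a(f)\|=\|f\|$, and by $\cN$ the number operator. The Hamiltonian $\cH_N$ acts on the $n$-particle sector as
\[
\sum_{j=1}^n\hp_j^2+\frac1N\sum_{i<j}V(x_i-x_j),
\]
with domain $L^2_a\cap H^2$. A state is a density matrix $\varrho$ on $\cF$, and it evolves as $\varrho_t=e^{-i\cH_Nt/\eps}\varrho\, e^{i\cH_Nt/\eps}$. Solutions of \eqref{eq:schr} are a special case. The reduced densities have the kernels
\[
\gamma^{(k)}(x_1,\dots,x_k;y_1,\dots,y_k)=\frac1{k!}\tr\big(a^*_{y_1}\cdots a^*_{y_k}a_{x_k}\cdots a_{x_1}\varrho\big).
\]
We write $\gamma=\gamma^{(1)}$, and recall that $0\le\gamma\le1$.

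\medskip

{\it Quasi-free states and entropy.} For a trace class operator $0\le\omega\le1$, let $G_\omega$ be the quasi-free state with one-particle density $\omega$ and no pairing. Its $k$-particle density is $\omega^{\wedge k}$, the restriction of $\omega^{\otimes k}$ to antisymmetric functions. It is a Slater determinant when $\omega$ is a projection.

Let $S(\varrho)=-\tr\varrho\log\varrho$, let $S(\cdot\|\cdot)$ be the relative entropy, and set
\[
s(u)=-u\log u-(1-u)\log(1-u).
\]
If $\varrho$ has one-particle density $\gamma$ and $\tr s(\gamma)<\infty$, then
\[
S(\varrho\|G_\gamma)=\tr s(\gamma)-S(\varrho)\ge0 .
\]
We measure the distance of $\varrho$ from $G_\omega$ by
\begin{equation}\label{eq:D}
\cD(\varrho,\omega)=\frac1N\tn{\gamma-\omega}+\frac1NS(\varrho\|G_\gamma).
\end{equation}

\medskip

{\it Husimi measures.} For $z=(q,p)\in\bR^6$ we put $dz=(2\pi)^{-3}dq\,dp$. Fix a real $g\in C_c^\infty(\bR^3)$, supported in the unit ball, with $\|g\|_2=1$. Let
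\[
\sigma=\sqrt\eps=N^{-1/6},\qquad g_\sigma(x)=\sigma^{-3/2}g(x/\sigma),\qquad g_z(x)=g_\sigma(x-q)e^{ip\cdot x/\eps}.
\]
Since $N\eps^3=1$, we have $N\int|g_z\rangle\langle g_z|dz=1$. For an operator $\gamma$ and a function $f$ we define
\[
m_\gamma(z)=\langle g_z,\gamma g_z\rangle,\qquad \Op(f)=N\int f(z)|g_z\rangle\langle g_z|\,dz .
\]
The map $(\cT\psi)(z)=\sqrt N\langle g_z,\psi\rangle$ is an isometry from $\h$ into $L^2(dz)$. We use the same letter for its tensor powers.

A state $\varrho$ defines a probability measure on configurations $Z=(z_1,\dots,z_n)$, $n\ge0$, called its Husimi measure. It is linear in $\varrho$, depends only on the blocks of $\varrho$ with fixed particle number, and has density $|\cT\psi|^2$ for a normalized $n$-particle vector $\psi$. We denote its expectation by $\bE_\varrho$. The empirical measure $\mu_Z=N^{-1}\sum_j\delta_{z_j}$ satisfies $\bE_\varrho\,\mu_Z=m_\gamma\,dz$. More generally, the $k$-point correlation function is
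\begin{equation}\label{eq:corr}
N^k\tr\big(a^*(g_{z_1})\cdots a^*(g_{z_k})a(g_{z_k})\cdots a(g_{z_1})\varrho\big).
\end{equation}
We identify a density $f$ with the measure $f\,dz$, and compare finite measures in the bounded Lipschitz distance
\[
d(\mu,\nu)=\sup\Big\{\int\phi\,d(\mu-\nu):\ |\phi|\le1,\ \operatorname{Lip}\phi\le1\Big\}.
\]

\medskip

{\it The effective equations.} If $0\le\omega_N\le1$ and $\tr(1+\hp^2)\omega_N<\infty$, then \eqref{eq:HF} has a unique global solution in this class. It conserves the spectrum and the Hartree-Fock energy, which is the expectation of $\cH_N$ in $G_{\omega_{N,t}}$; see \cite{BDF,Ch,Za}.

For \eqref{eq:VP} we fix $\alpha>9$ and take data with
\begin{equation}\label{eq:f0}
0\le f_0\le A\langle p\rangle^{-\alpha},\qquad\int f_0\,dz=1,\qquad\int\langle p\rangle^\alpha f_0\,dz\le A .
\end{equation}
Lions and Perthame \cite{LP} (see also \cite{Pa}) construct a global solution, for either sign of $\kappa$. Their estimates bound $\int|p|^7f_t\,dz$ on $[0,T]$ in terms of $\kappa,\alpha,A,T$, and hence $\|E_t\|_\infty\le C$. Momenta therefore change by at most $C$ along characteristics, and
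\begin{equation}\label{eq:ft}
f_t\le C\langle p\rangle^{-\alpha},\qquad\int\langle p\rangle^\alpha f_t\,dz\le C,\qquad\|\rho_{f_t}\|_\infty\le C\qquad(0\le t\le T).
\end{equation}
In particular $E_t$ is log-Lipschitz, and $f_t=f_0\circ\Phi_t^{-1}$ for a volume preserving flow $\Phi_t$. The solution is unique among those with bounded density \cite{Lo}.

\medskip

{\it Main results.} We set $\vartheta=\alpha/(\alpha+3)\in(3/4,1)$. Constants $C,c>0$ depend only on $\kappa,\alpha,A,T,g$, and on $\beta$ and $k$ where these appear.

\begin{thm}\label{thm:main}
Let $\kappa\in\bR$, $\alpha>9$ and $A,T>0$. Let $0\le\omega_N\le1$ satisfy $\tr\omega_N=N$, the bounds \eqref{eq:semi}, and
\begin{equation}\label{eq:decay}
\omega_N\le A\langle\hp\rangle^{-\alpha},\qquad\tr\big(|x|^2+\langle\hp\rangle^\alpha\big)\omega_N\le AN .
\end{equation}
Let $\varrho_N$ be a state on $\cF$, with one-particle density $\gamma_N$, such that
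\begin{equation}\label{eq:mom}
\tr\big(|x|^2+\hp^2\big)\gamma_N\le AN,\qquad\tr\cN^3\varrho_N\le AN^3 .
\end{equation}
Let $\varrho_{N,t}$ be its many-body evolution, and let $\omega_{N,t}$ solve \eqref{eq:HF} with $\omega_{N,0}=\omega_N$. Then, for every $0<\beta<1/8$,
\begin{equation}\label{eq:main}
\sup_{0\le t\le T}\cD(\varrho_{N,t},\omega_{N,t})\le C\Big(\cD(\varrho_N,\omega_N)+N^{-\vartheta/3}\Big)^\beta .
\end{equation}
In particular, if $\varrho_N=G_{\omega_N}$, then $\tn{\gamma_{N,t}-\omega_{N,t}}\le CN^{1-\vartheta\beta/3}$ on $[0,T]$.
\end{thm}

Since $\vartheta>3/4$, the exponent $\vartheta\beta/3$ can always be taken larger than $1/32$. It approaches $1/24$ for rapidly decaying data.

The paper \cite{BJPSS} assumes, among other bounds, that the commutators of $\sqrt{\omega_N}$ with $x$ and $\hp$ have Hilbert-Schmidt norm at most $C\eps N^{1/2}$. This implies \eqref{eq:semi}, by the Leibniz rule. The perturbed quasi-free states considered there are discussed in Appendix \ref{app:data}. The hypotheses on $\omega_N$ hold, for every $\alpha$, if $\omega_N=\Op(f)$ for a compactly supported probability density $f\le1$ of bounded variation. They also hold for the Fermi-Dirac states of $\hp^2+|x|^2$, down to and including zero temperature; for \eqref{eq:semi} see \cite{FM,CLLS}.

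The higher reduced densities converge as well.

\begin{thm}\label{thm:k}
In the setting of Theorem \ref{thm:main}, let $k\in\mathbb N$ and assume also that $\tr\cN^{2k}\varrho_N\le AN^{2k}$. Then, for $0\le t\le T$,
\[
\tn{\gamma^{(k)}_{N,t}-\omega_{N,t}^{\wedge k}}\le CN^k\,\cD(\varrho_{N,t},\omega_{N,t})^{1/(24k)} .
\]
\end{thm}

Both theorems rest on the following derivation of the Vlasov-Poisson equation. It requires no regularity of $f_0$, and no bound on the energy or the entropy of the state.

\begin{thm}\label{thm:vlasov}
Let $\kappa\in\bR$, $\alpha>9$ and $A,T>0$. Let $f_t$ solve \eqref{eq:VP} with data satisfying \eqref{eq:f0}. Let $\varrho$ be any state on $\cF$, and let $\eta\ge\bE_\varrho\,d(\mu_Z,f_0)+N^{-\vartheta/6}$. Then, for $0\le t\le T$,
\begin{equation}\label{eq:vlasov}
cN^{-1/6}\le\bE_{\varrho_t}\,d(\mu_Z,f_t)\le C\eta\exp\big(C\sqrt{|\log\eta|}\big).
\end{equation}
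\end{thm}

For $\varrho=G_{\omega_N}$ as in Theorem \ref{thm:main} and $f_0=m_{\omega_N}$, the initial distance is $O(N^{-1/6})$ by Lemma \ref{lem:init} below. The two sides of \eqref{eq:vlasov} then have the same exponent in the limit $\alpha\to\infty$.

\medskip

In Section \ref{sec:current} we derive a continuity equation for the Husimi measure and represent its solution by trajectories. In Section \ref{sec:growth} we compare these trajectories with the Vlasov flow and prove Theorem \ref{thm:vlasov}. Theorems \ref{thm:main} and \ref{thm:k} are proved in Section \ref{sec:proof}. The appendices contain moment bounds, the comparison with the initial data of \cite{BJPSS}, and the changes needed for other potentials.

\section{The evolution of the Husimi measure}\label{sec:current}

Let $\sigma\le r\le1/4$ and $P\ge1$. Let $F(x)=-\nabla V(x)=\kappa x/|x|^3$, and let $F_r$ be obtained from $F$ by a smooth radial cutoff near the origin. Thus $F_r$ is odd, $F_r=F$ for $|x|\ge r$, and
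\begin{equation}\label{eq:Fr}
|F_r(x)|\le\frac{C}{(|x|+r)^2},\qquad|\nabla F_r(x)|\le\frac C{(|x|+r)^3},\qquad\|F-F_r\|_{L^1}\le Cr .
\end{equation}
The cutoff is only a tool of the proof; the dynamics is always generated by $V$. For a finite measure $\mu$ on phase space, put
\[
F_r*\mu(q)=\int F_r(q-q')\,\mu(dz'),\qquad b[\mu](z)=\big(2p,\ F_r*\mu(q)\big).
\]
Let $\Pi$ be a finite measure on absolutely continuous paths $z:[0,T]\to\bR^6$, with time marginals $\mu_t$. Its failure to solve the equations of motion, at momenta below $P$, is measured by
\[
e_\Pi(t)=\int\mathbf 1(|p(t)|\le P)\,\big|\dot z(t)-b[\mu_t](z(t))\big|\,d\Pi .
\]

\begin{prp}\label{prp:paths}
(a) Let $1\le n\le2N$, let $\psi\in L^2_a(\bR^{3n})\cap H^2$ be normalized, and let $\psi_t=e^{-i\cH_Nt/\eps}\psi$. There is a random absolutely continuous path $Z(t)\in\bR^{6n}$ such that $Z(t)$ has density $|\cT\psi_t|^2$ for every $t$, and such that $\Pi=N^{-1}\sum_j\delta_{z_j(\cdot)}$ satisfies
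\[
\bE\,e_\Pi(t)\le CP^3r\log(1/r)\qquad\text{for a.e. }t.
\]
(b) Let $\omega_t$ solve \eqref{eq:HF}, with $0\le\omega_0\le1$, $\tr\omega_0=N$ and $\tr\hp^2\omega_0<\infty$. There is a probability measure $\Pi$ on absolutely continuous paths, with marginals $m_{\omega_t}$, such that $e_\Pi(t)\le CP^3r\log(1/r)$ for a.e.\ $t$.
\end{prp}

We will use the superposition principle \cite[Theorem 3.4]{AC} in the following form. Suppose that a weakly continuous family of probability densities $h_t$ on $\bR^d$ solves $\partial_th+\operatorname{div}(Bh)=0$, with $\int_0^T\!\int|B|h<\infty$. Then there is a probability measure on absolutely continuous solutions of $\dot Z=B(t,Z)$ whose time marginals are $h_t$.

The main point is to find a good current for a single pair interaction. For $\tau>0$ let
\[
v_\tau(x)=\frac1{|x|^2+\tau^2},\qquad u_\tau(x)=x\,v_\tau(x).
\]
Then
\begin{equation}\label{eq:rep}
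V=\frac{2\kappa}\pi\int_0^\infty v_\tau\,d\tau,\qquad F=\frac{4\kappa}\pi\int_0^\infty u_\tau v_\tau\,d\tau .
\end{equation}
In the next lemma $\psi=\psi(x_1,x_2,\zeta)$, where $\zeta$ runs over an auxiliary $\sigma$-finite measure space. The transform $\cT$ acts on $x_1$ and $x_2$, and functions on $\bR^3$ act by multiplication in the variable $x=x_1-x_2$. We define
\begin{equation}\label{eq:J}
J=\frac{4\kappa}\pi\int_0^\infty\Re\Big(\cT u_\tau\psi\ \overline{\cT v_\tau\psi}\Big)d\tau .
\end{equation}

\begin{lem}\label{lem:pair}
Let $\|\psi\|\le1$, and suppose that $x_1-x_2$ has a bounded density under $|\psi|^2$. Then $J$ is integrable, $J=0$ almost everywhere on $\{\cT\psi=0\}$, and
\begin{equation}\label{eq:div}
\frac2\eps\Im\big(\overline{\cT\psi}\ \cT V\psi\big)=-(\nabla_{p_1}-\nabla_{p_2})\cdot J .
\end{equation}
Suppose in addition that there are $\theta>0$ and a probability density $\nu$ such that
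\begin{equation}\label{eq:pauli}
\int|\langle f,\psi(\cdot,x_2,\zeta)\rangle|^2d\zeta\le\theta\,\|f\|^2\,\nu(x_2)
\end{equation}
for a.e.\ $x_2$ and all $f\in\h$. Then
\begin{equation}\label{eq:Jbound}
\int_{|p_1|\le P}\Big|J-F_r(q_1-q_2)|\cT\psi|^2\Big|\,dz_1dz_2d\zeta\le C\big(N\theta P^3+1\big)\,r\log(1/r).
\end{equation}
\end{lem}

\begin{proof}
{\it The identity.} With a constant $C_\psi$ depending on the bound for the density of $x$,
\[
\|u_\tau\psi\|\le C_\psi\min(1,\tau^{-1}),\qquad\|v_\tau\psi\|\le C_\psi\min(\tau^{-1/2},\tau^{-2}).
\]
Hence \eqref{eq:J} converges in $L^1$, and the first integral in \eqref{eq:rep}, applied to $\psi$, converges in $L^2$.

Write $|\cT\psi|^2$ as an integral over $(x_1,x_2)$ and $(x_1',x_2')$. It depends on the momenta only through the phase $e^{-i(p_1\cdot(x_1-x_1')+p_2\cdot(x_2-x_2'))/\eps}$. The left side of \eqref{eq:div}, with $v_\tau$ in place of $V$, is the same integral with the additional factor
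\[
\frac{v_\tau(x)-v_\tau(x')}{i\eps}=-\frac{x-x'}{i\eps}\cdot\big(u_\tau(x)v_\tau(x')+v_\tau(x)u_\tau(x')\big).
\]
The factor $(x-x')/(i\eps)$ is produced by applying $\nabla_{p_1}-\nabla_{p_2}$ to the phase. Integration over $\tau$ gives \eqref{eq:div}.

For fixed $q_1,q_2,\zeta$, the function $\cT\psi$ is analytic in $(p_1,p_2)$, because $g$ has compact support. Either it is nonzero almost everywhere, or $g_\sigma(x_1-q_1)g_\sigma(x_2-q_2)\psi$ vanishes. In the second case $J$ vanishes too.

{\it The estimate.} Fix $q_1,q_2$, set $y=q_1-q_2$, and let $B_y$ be the ball of radius $2\sigma$ around $y$. Only the values of $x$ in $B_y$ contribute to $\cT\phi\psi$, for any function $\phi(x)$. Plancherel's theorem in $p_1,p_2$ gives
\begin{equation}\label{eq:far}
\int|\cT\phi\psi|^2dp_1dp_2d\zeta\le C\sup_{B_y}|\phi|^2\ \nu_2(q_1,q_2),
\end{equation}
where $\nu_2$ is the convolution of $\int|\psi|^2d\zeta$ with $g_\sigma^2\otimes g_\sigma^2$, up to reflection, so that $\int\nu_2\le1$. Next use Plancherel's theorem in $p_2$ only, and apply \eqref{eq:pauli} with $f=g_{z_1}\overline{\phi(\cdot-x_2)}$. For every $p_1$ we find
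\begin{equation}\label{eq:near}
\begin{split}
\int|\cT\phi\psi|^2dp_2d\zeta&\le CN\theta\int g_\sigma(x_2-q_2)^2\,\|g_{z_1}\phi(\cdot-x_2)\|^2\,\nu(x_2)\,dx_2\\
&\le CN\theta\Big(\sigma^{-3}\int_{B_y}|\phi|^2\Big)\nu_1(q_2),
\end{split}
\end{equation}
where $\nu_1(q_2)=\int g_\sigma(x_2-q_2)^2\nu(x_2)dx_2$ is a probability density. We distinguish three regions.

Suppose first that $|y|\le4\sigma$. The mean squares of $u_\tau$ and $v_\tau$ over $B_y$ are at most $C\min(\sigma^{-2},\tau^{-2})$ and $C\min(\sigma^{-3}\tau^{-1},\tau^{-4})$. By \eqref{eq:near} and the Cauchy-Schwarz inequality,
\[
\int|J|\,dp_2d\zeta\le CN\theta\,\nu_1(q_2)\Big(\int_0^\sigma\sigma^{-5/2}\tau^{-1/2}d\tau+\int_\sigma^\infty\tau^{-3}d\tau\Big)\le CN\theta\,\nu_1(q_2)\,\sigma^{-2}.
\]
The term $F_r(y)|\cT\psi|^2$ obeys the same bound, by \eqref{eq:near} with $\phi=1$. After integration over $y$, $q_2$ and $|p_1|\le P$, this region contributes at most $CN\theta P^3\sigma$.

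For $|y|>4\sigma$ we write
\begin{equation}\label{eq:split}
\begin{split}
\cT u_\tau\psi\ \overline{\cT v_\tau\psi}-u_\tau(y)v_\tau(y)|\cT\psi|^2
={}&\cT(u_\tau-u_\tau(y))\psi\ \overline{\cT v_\tau\psi}\\
&+u_\tau(y)\,\cT\psi\ \overline{\cT(v_\tau-v_\tau(y))\psi}.
\end{split}
\end{equation}
On $B_y$ we have $|u_\tau|\le C(|y|+\tau)^{-1}$ and $v_\tau\le C(|y|+\tau)^{-2}$, and each gradient gains a factor $(|y|+\tau)^{-1}$. In both terms on the right of \eqref{eq:split}, the product of the suprema of the two multipliers is therefore at most $C\sigma(|y|+\tau)^{-4}$. Its integral over $\tau$ is at most $C\sigma|y|^{-3}$. By \eqref{eq:rep} and \eqref{eq:near}, the region $4\sigma<|y|\le1$ contributes at most
\[
CN\theta P^3\int_{4\sigma<|y|\le1}\big(\sigma|y|^{-3}+|F-F_r|(y)\big)dy\le CN\theta P^3\,r\log(1/r).
\]
For $|y|>1$ we use \eqref{eq:far} instead, and the contribution is at most $C\sigma$.
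\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:paths}]
{\it The kinetic term.} Integration by parts gives $\cT\hp=(p-i\eps\nabla_q)\cT$. Consequently
\[
\frac2\eps\Im\big(\overline{\cT\psi}\ \cT\hp^2\psi\big)=-\nabla_q\cdot K,\qquad
K=2\Re\big(\overline{\cT\psi}\ \cT\hp\psi\big).
\]
The current $K$ is integrable for $\psi\in H^1$, and it vanishes where $\cT\psi$ does. Moreover
\begin{equation}\label{eq:kin}
\big\|K-2p|\cT\psi|^2\big\|_{L^1}\le2\eps\|\cT\psi\|\,\|\nabla_q\cT\psi\|=2\eps\|\nabla g_\sigma\|\,\|\psi\|^2\le C\sigma\|\psi\|^2 .
\end{equation}

{\it Proof of (a).} Let $h_t=|\cT\psi_t|^2$. For $j\ne k$ we apply Lemma \ref{lem:pair} to the variables $x_j,x_k$, after applying $\cT$ to the remaining variables, which play the role of $\zeta$. Call the resulting current $J_{jk}$, so that $J_{kj}=-J_{jk}$. The density of $x_j-x_k$ is bounded uniformly in $t$, by the Sobolev inequality, because $\psi_t$ is bounded in $H^2$. For fixed $x_k$, the function $\psi_t$ is antisymmetric in $n-1$ variables. Hence \eqref{eq:pauli} holds with $\theta=1/(n-1)$, and with $\nu$ the density of $x_k$.

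The Schr\"odinger equation now reads
\[
\partial_th+\sum_j\Big(\nabla_{q_j}\cdot K_j+\nabla_{p_j}\cdot\frac1N\sum_{k\ne j}J_{jk}\Big)=0 .
\]
The currents are integrable and vanish almost everywhere on $\{h=0\}$. The superposition principle thus gives a random path with $\dot q_j=K_j/h$ and $\dot p_j=N^{-1}\sum_{k\neq j}J_{jk}/h$. Since $F_r(0)=0$, the bounds \eqref{eq:kin} and \eqref{eq:Jbound} give
\[
\bE\,e_\Pi(t)\le C\frac nN\sigma+C\frac{n(n-1)}{N^2}\Big(\frac{NP^3}{n-1}+1\Big)r\log(1/r)\le CP^3r\log(1/r).
\]
For $n=1$ only the first term is present.

{\it Proof of (b).} Write $\omega_t=\sum_i\lambda_i|\varphi_i\rangle\langle\varphi_i|$ and $m=m_{\omega_t}=N^{-1}\sum_i\lambda_i|\cT\varphi_i|^2$. For $\zeta=(i,j)$ with $i<j$, put
\[
\psi_\zeta=N^{-1}\sqrt{\lambda_i\lambda_j}\,(\varphi_i\otimes\varphi_j-\varphi_j\otimes\varphi_i).
\]
Then $\sum_\zeta\|\psi_\zeta\|^2\le1$, and the potential part of \eqref{eq:HF} is
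\[
[V*\rho_t-X_t,\omega_t]=N\tr_2\sum_\zeta\big[V(x_1-x_2),|\psi_\zeta\rangle\langle\psi_\zeta|\big].
\]
The density of $x_1-x_2$ is at most $\|\rho_t\|_2^2$. This is bounded on $[0,T]$, because $\sqrt{\rho_t}$ is bounded in $H^1$. Also
\[
\sum_\zeta|\langle f,\psi_\zeta(\cdot,x_2)\rangle|^2=N^{-2}\big(\langle f,\omega_tf\rangle\,\omega_t(x_2,x_2)-|\omega_tf(x_2)|^2\big)\le N^{-1}\|f\|^2\rho_t(x_2),
\]
so \eqref{eq:pauli} holds with $\theta=1/N$. Finally,
\begin{equation}\label{eq:exch}
\sum_\zeta|\cT\psi_\zeta(z,z')|^2=m(z)m(z')-|\langle g_z,\omega_tg_{z'}\rangle|^2 .
\end{equation}
Integrating \eqref{eq:div} over $z'$ and $\zeta$, we obtain
\[
\partial_tm+\nabla_q\cdot\bar K+\nabla_p\cdot\bar J=0,\qquad\bar K=\frac1N\sum_i\lambda_iK[\varphi_i],\qquad\bar J(z)=\sum_\zeta\int J(z,z',\zeta)\,dz' .
\]
Both currents are integrable and vanish almost everywhere on $\{m=0\}$; for $\bar J$ this follows from \eqref{eq:exch}. The last term in \eqref{eq:exch} has integral $N^{-2}\tr\omega_t^2\le N^{-1}\le r^6$, while $|F_r|\le Cr^{-2}$. Hence \eqref{eq:Jbound} gives
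\[
\int_{|p|\le P}|\bar J-(F_r*m)m|\,dz\le CP^3r\log(1/r).
\]
The claim follows from \eqref{eq:kin} and the superposition principle.
\end{proof}

\section{Bounds on the distance from the Vlasov flow}\label{sec:growth}

In this section we prove Theorem \ref{thm:vlasov}, together with its counterpart for the Hartree-Fock equation.

\begin{prp}\label{prp:HFV}
Let $f_t$ be as in Theorem \ref{thm:vlasov}, and let $\omega_t$ be as in Proposition \ref{prp:paths}(b). If $\eta\ge d(m_{\omega_0},f_0)+N^{-\vartheta/6}$, then $d(m_{\omega_t},f_t)\le C\eta\exp(C\sqrt{|\log\eta|})$ for $0\le t\le T$.
\end{prp}

We tile phase space by cells $\cC$, each the product of a cube of side $r$ in $q$ and a unit cube in $p$. Their volume is $|\cC|=(2\pi)^{-3}r^3$. We call a cell {\it crowded} for $\mu$ if $\mu(\cC)>4|\cC|$, and denote by $\cro(\mu)$ the total mass of the crowded cells.

\subsection{The exclusion principle}

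\begin{lem}\label{lem:crowd}
For every state with $n\le2N$ particles and every $\sigma\le r\le1/4$, we have $\bE\cro(\mu_Z)\le Cr^3$.
\end{lem}

\begin{proof}
Let $n_\cC=N\mu_Z(\cC)$, $\lambda=N|\cC|$ and $k=\lfloor\lambda\rfloor$. Since $\|a(g_z)\|=1$, formula \eqref{eq:corr} implies
\[
\bE\,n_\cC(n_\cC-1)\cdots(n_\cC-k)\le\lambda^k\,\bE\,n_\cC .
\]
If $n_\cC>4\lambda$, each of the last $k$ factors exceeds $3\lambda$. Therefore $\bE\,n_\cC\mathbf 1(n_\cC>4\lambda)\le3^{-k}\,\bE\,n_\cC$. Summing over cells gives $\bE\cro(\mu_Z)\le2\cdot3^{-k}$. This proves the claim, because $N\ge r^{-6}$ implies $\lambda\ge cr^{-3}$.
\end{proof}

\subsection{Stability of the Vlasov flow}

The next estimate is deterministic. It uses no bound on the spatial density of $\mu_t$.

\begin{lem}\label{lem:stab}
Let $f_t$ be as in Theorem \ref{thm:vlasov}. Let $0<r\le1/4$ and $\Lambda=\sqrt{\log(1/r)}$, and let $P$ exceed a sufficiently large constant. Let $\Pi$ be a measure of mass at most $2$ on absolutely continuous paths, with marginals $\mu_t$. Then, for $0\le t\le T$,
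\[
d(\mu_t,f_t)\le Ce^{C\Lambda}\Big(d(\mu_0,f_0)+P^{-\alpha}+r+\int_0^t\big(e_\Pi(t')+r^{-2}\cro(\mu_{t'})\big)dt'\Big).
\]
\end{lem}

\begin{proof}
{\it The coupling.} We write $|\mu|$ for total mass. Add to phase space a point at distance $1$ from all others, and truncate the other distances at $2$. Kantorovich duality on this space gives a measure $\pi(dz,d\bar z)$, with marginals $\pi_1\le\mu_0$ and $\pi_2\le f_0$, such that
\[
\int|z-\bar z|\,d\pi+|\mu_0-\pi_1|+|f_0-\pi_2|=d(\mu_0,f_0).
\]
We discard the pairs with $|\bar p|>P/2$, which have mass at most $CP^{-\alpha}$. We continue $z$ according to $\Pi$, conditioned on its starting point, and $\bar z$ by the flow $\Phi_t$. This defines a measure $\Sigma$ on pairs of paths. Its marginals at time $t$ are bounded by $\mu_t$ and by $f_t$. Set
\[
w=\min\big(1,\ \Lambda|q-\bar q|+|p-\bar p|\big),\qquad Q(t)=\int w\,d\Sigma+(|\Pi|-|\Sigma|)+(1-|\Sigma|).
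\]
Then
\[
d(\mu_t,f_t)\le2Q(t),\qquad Q(0)\le C\Lambda\,d(\mu_0,f_0)+CP^{-\alpha}.
\]
We have $\dot w=0$ almost everywhere on $\{w=1\}$. On $\{w<1\}$ we have $|p|\le P/2+C\le P$. Moreover $\|E_t-F_r*f_t\|_\infty\le Cr$, by \eqref{eq:ft} and \eqref{eq:Fr}. Hence
\begin{equation}\label{eq:Qdot}
\dot Q\le2\Lambda Q+2\Lambda e_\Pi+Cr+I,\qquad I=\int_{w<1}\big|F_r*\mu_t(q)-F_r*f_t(\bar q)\big|\,d\Sigma .
\end{equation}
It remains to show that, at every fixed time,
\begin{equation}\label{eq:I}
I\le C\Lambda Q+Cr^{-2}\cro(\mu_t).
\end{equation}

{\it A potential estimate.} Let $\cG$ be the set of pairs for which $w<1$ and $z$ is not in a crowded cell. We claim that, for all $y,y'\in\bR^3$ and $0<l\le\infty$,
\begin{equation}\label{eq:pot}
\int_{\cG\cap\{|\bar q-y'|\le l\}}\Big(\frac1{(|q-y|+r)^2}+\frac1{(|\bar q-y|+r)^2}\Big)d\Sigma\le C\min(l,1).
\end{equation}
For the second term this holds because $\rho_{f_t}$ is bounded and has mass one.

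For the first term, split the domain into the layers $2^k\le\langle\bar p\rangle<2^{k+1}$, $k\ge0$. By \eqref{eq:ft}, the $k$-th layer has mass
\[
M_k\le C2^{(3-\alpha)k}\min(l,1)^3 .
\]
On this layer $|p|\le2^{k+2}$. Since no crowded cell occurs, its part with $|q-y|\le R$ has mass at most $C2^{3k}R^3$, for every $R\ge r$. Splitting at $|q-y|=R$, we see that the layer contributes at most $C2^{3k}R+M_kR^{-2}$. This bound also holds for $R<r$, since then its second term suffices. The choice $R=2^{-k}M_k^{1/3}$ gives
\[
C2^{2k}M_k^{1/3}\le C2^{(3-\alpha/3)k}\min(l,1).
\]
The sum over $k$ converges because $\alpha>9$, and \eqref{eq:pot} follows.

{\it Proof of \eqref{eq:I}.} The pairs in $\{w<1\}\setminus\cG$ contribute at most $Cr^{-2}\cro(\mu_t)$ to $I$. Next, write $\mu_t$ and $f_t$ as the two marginals of $\Sigma|_\cG$ plus nonnegative remainders. Each remainder has mass at most $Q+\cro(\mu_t)$. By \eqref{eq:pot} with $l=\infty$, their fields, integrated over $\cG$, contribute at most $C(Q+\cro(\mu_t))$. What is left is bounded by
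\[
\iint_{\cG\times\cG}\big|F_r(q-q')-F_r(\bar q-\bar q')\big|\,d\Sigma\,d\Sigma' .
\]
Let $\delta=|q-\bar q|$ and $\delta'=|q'-\bar q'|$. By symmetry it suffices to integrate over $\delta'\le\delta$. We fix the unprimed pair and integrate over the primed one.

Where $|\bar q-\bar q'|\ge4\delta$, the integrand is at most $C\delta(|\bar q-\bar q'|+r)^{-3}$. Its integral against $f_t$ is at most $C\delta\log(1/r)=C\Lambda^2\delta$. Where $|\bar q-\bar q'|<4\delta$, we estimate the two forces separately, and \eqref{eq:pot} with $l=4\delta$ gives $C\delta$. Since $\Lambda\delta\le w$ on $\cG$, the double integral is at most $C\Lambda Q$. This proves \eqref{eq:I}, and Gronwall's lemma concludes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:vlasov} and of Proposition \ref{prp:HFV}}

Testing with a constant shows that $d(\mu_Z,f_0)\ge|n/N-1|$, while $d(\mu_Z,f_t)\le n/N+1$. The upper bound in \eqref{eq:vlasov} is therefore trivial unless $\eta$ is small. In that case we choose
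\[
r=\eta^{1/\vartheta}\ge\sigma,\qquad P=\eta^{-1/\alpha},\qquad\text{so that}\qquad P^{-\alpha}=P^3r=\eta .
\]
For $\psi$ as in Proposition \ref{prp:paths}(a), we apply Lemma \ref{lem:stab} to each realization of the random path and take expectations. With Lemma \ref{lem:crowd} we obtain
\begin{equation}\label{eq:linear}
\bE_{\psi_t}\,d(\mu_Z,f_t)\le Ce^{C\Lambda}\big(\bE_\psi\,d(\mu_Z,f_0)+\eta\big).
\end{equation}
The constants do not depend on the $H^2$ norm of $\psi$, and both sides are continuous in $\psi\in L^2_a$. So \eqref{eq:linear} holds for all normalized vectors with $n\le2N$ particles, the case $n=0$ being trivial. It also holds for $n>2N$, since then $n/N+1\le3(n/N-1)$. By linearity it holds for every state $\varrho$. As $\Lambda\le C\sqrt{|\log\eta|}$, this is the upper bound in \eqref{eq:vlasov}.

For the lower bound we may assume $n\le2N$. The balls of radius $cN^{-1/6}$ around $z_1,\dots,z_n$ carry at most half of the mass of the bounded function $f_t$, if $c$ is small. Now test with $\phi(z)=-\min(1,\min_j|z-z_j|)$.

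Proposition \ref{prp:HFV} follows from Proposition \ref{prp:paths}(b) and Lemma \ref{lem:stab}, with the same $r$ and $P$. Indeed $m_{\omega_t}\le1$, so there are no crowded cells. \qed

\section{Proof of main results}\label{sec:proof}

We work in the setting of Theorem \ref{thm:main} and put $h_0=|x|^2+\hp^2$. By Lemma \ref{lem:moments} in the appendix,
\begin{equation}\label{eq:momt}
\tr h_0\gamma_{N,t}+\tr h_0\omega_{N,t}\le CN\qquad(0\le t\le T).
\end{equation}
The $i$-th eigenvalue of $h_0$ is at least $c(i/N)^{1/3}$. Hence, if $\gamma\ge0$ and $\tr h_0\gamma\le CN$, the decreasingly ordered eigenvalues of $\gamma$ satisfy
\begin{equation}\label{eq:kyfan}
\sum_i(i/N)^{1/3}\lambda_i(\gamma)\le CN .
\end{equation}
We need three lemmas.

\begin{lem}\label{lem:cont}
Let $0<\eta\le1/2$. If $0\le\gamma_i\le1$, $\tr h_0\gamma_i\le CN$ and $\tn{\gamma_1-\gamma_2}\le N\eta$, then $\tr s(\gamma_i)\le CN$ and
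\[
|\tr s(\gamma_1)-\tr s(\gamma_2)|\le CN\eta\log(1/\eta).
\]
If $0\le\phi_i\le1$, $\int|z|^2\phi_i\,dz\le C$ and $\|\phi_1-\phi_2\|_{L^1}\le\eta$, then $\int|s(\phi_1)-s(\phi_2)|dz\le C\eta\log(1/\eta)$.
\end{lem}

\begin{proof}
Concavity gives $|s(a)-s(b)|\le s(|a-b|)$. Also $s(u)\le Ku+e^{-K}$ for every real $K$. With $K=(i/N)^{1/3}$ and \eqref{eq:kyfan}, the latter bound gives $\tr s(\gamma_i)\le CN$.

By Lidskii's inequality, the numbers $\delta_i=|\lambda_i(\gamma_1)-\lambda_i(\gamma_2)|$ have sum at most $N\eta$. Taking $K=4\log(1/\eta)+\eta(i/N)^{1/3}$, we find
\[
\sum_is(\delta_i)\le4N\eta\log(1/\eta)+CN\eta+C\eta^4N\eta^{-3}.
\]
For functions, take $K=4\log(1/\eta)+\eta|z|^2$.
\end{proof}

\begin{lem}\label{lem:init}
Let $\varrho$ have one-particle density $\gamma$, with $\tr(1+h_0)\gamma\le CN$, and let $S(\varrho\|G_\gamma)\le N\delta$. Then
\[
\bE_\varrho\,d(\mu_Z,m_\gamma)\le C\big(\delta^{1/2}+N^{-1/6}\big).
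\]
\end{lem}

\begin{proof}
We use a dyadic decomposition, as in \cite{FG}. Let $U_0=[-1,1)^6$ and $U_k=2^kU_0\setminus2^{k-1}U_0$ for $k\ge1$. The mass $M_k=\int_{U_k}m_\gamma\,dz$ is at most $C4^{-k}$. For $j\ge0$, divide $U_k$ into $n_{jk}\le C2^{6(j+k)}$ dyadic cubes $\cC$ of side $2^{-j}$, and let $X_{jk}=\sum_\cC|\mu_Z(\cC)-m_\gamma(\cC)|$. Approximating a Lipschitz function by step functions, level by level, gives
\[
d(\mu_Z,m_\gamma)\le C\sum_{j,k\ge0}2^{-j}X_{jk}.
\]
For $|\phi|\le1$, Wick's rule and \eqref{eq:corr} imply
\[
\bE_{G_\gamma}e^{N\int\phi\,d\mu_Z}=\det\big(1+\gamma\Op(e^\phi-1)\big)\le\exp\Big(N\int(\phi+\phi^2)\,m_\gamma\,dz\Big).
\]
Let $0<b\le1$. We apply this to all functions equal to $\pm b$ on each cube and to zero outside $U_k$, and sum over the signs. The result is $\bE_{G_\gamma}e^{bNX_{jk}}\le2^{n_{jk}}e^{Nb^2M_k}$.

Relative entropy does not increase under a measurement. The Husimi measures of $\varrho$ and $G_\gamma$ thus have relative entropy at most $N\delta$, and the entropy inequality gives
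\[
\bE_\varrho X_{jk}\le b^{-1}(\delta+n_{jk}/N)+bM_k .
\]
We also have $\bE_\varrho X_{jk}\le2M_k$. Optimizing over $b$, and using this second bound if the optimal $b$ exceeds $1$, we get
\[
\bE_\varrho X_{jk}\le C\sqrt{M_k\delta}+C\min\Big(M_k,\ 2^{3(j+k)}\sqrt{M_k/N}\Big).
\]
Therefore $\sum_j2^{-j}\bE_\varrho X_{jk}\le C\sqrt{M_k\delta}+C2^kM_k^{5/6}N^{-1/6}$, which is summable in $k$.
\end{proof}

From now on we take $f_0=m_{\omega_N}$. Then $0\le f_0\le1$. Since $g$ is smooth, \eqref{eq:decay} implies \eqref{eq:f0} with a larger constant. It also gives $\int|z|^2f_0\,dz\le C$, and this bound propagates because $E_t$ is bounded.

\begin{lem}\label{lem:reg}
For $0\le t\le T$ and $|y|\le\ell\le1/4$, we have
\begin{gather}
\|f_t(\cdot+y)-f_t\|_{L^1}\le C\ell\exp\big(C\sqrt{|\log\ell|}\big),\label{eq:transl}\\
N\int s(f_t)\,dz\le\tr s(\omega_N)+CN\sigma(1+|\log\sigma|).\label{eq:wehrl}
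\end{gather}
\end{lem}

\begin{proof}
For $z=(q,p)$, let $W_z=e^{i(p\cdot x-q\cdot\hp)/\eps}$ be the Weyl operator. By \eqref{eq:semi},
\begin{equation}\label{eq:weyl}
\tn{W_y\omega_NW_y^*-\omega_N}\le CN|y|,\qquad\text{and so}\qquad\|f_0(\cdot+y)-f_0\|_{L^1}\le C|y| .
\end{equation}
Let $\Lambda=\sqrt{|\log\ell|}$. Comparison with $F_\ell*f_t$ gives $|E_t(q)-E_t(q')|\le C(\Lambda^2|q-q'|+\ell)$. Gronwall's lemma, applied to $\Lambda|q-q'|+|p-p'|$, then shows that
\[
|\Phi_t^{-1}(z+y)-\Phi_t^{-1}(z)|\le\ell':=Ce^{C\Lambda}\ell .
\]
Let $\Omega(z)$ be the average of $|f_0-f_0(z)|$ over the ball of radius $2\ell'$ around $z$. By \eqref{eq:weyl}, $\int\Omega\,dz\le C\ell'$. If $|z-z'|\le\ell'$, averaging over the ball of radius $\ell'$ around $z$ gives $|f_0(z)-f_0(z')|\le C(\Omega(z)+\Omega(z'))$. Since $\Phi_t$ preserves volume, \eqref{eq:transl} follows.

For \eqref{eq:wehrl} we use the identity
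\[
\Op(m_{\omega_N})=N\int|\langle g_0,g_y\rangle|^2\,W_y\omega_NW_y^*\,dy,
\]
which is obtained by expanding $|g_0\rangle\langle g_0|$ in Weyl operators. The weight $N|\langle g_0,g_y\rangle|^2$ is a probability density with first moment at most $C\sigma$. By \eqref{eq:weyl}, $\tn{\Op(f_0)-\omega_N}\le CN\sigma$. Volume preservation and Jensen's inequality give
\[
N\int s(f_t)\,dz=N\int s(f_0)\,dz\le\tr s(\Op(f_0)).
\]
Lemma \ref{lem:cont} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\cD_0=\cD(\varrho_N,\omega_N)$ and $\eta=\cD_0^{1/2}+N^{-\vartheta/6}$. We may assume that $\eta$ is small, since $\cD(\varrho_{N,t},\omega_{N,t})\le C$ by \eqref{eq:momt} and Lemma \ref{lem:cont}. We write $L$ for factors of the form $C\exp(C\sqrt{|\log\eta|})$. Fix $t$, and abbreviate $\gamma=\gamma_{N,t}$, $\omega=\omega_{N,t}$ and $\bar\gamma=(\gamma+\omega)/2$.

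{\it Weak convergence.} We have $\|m_{\gamma_N}-f_0\|_{L^1}\le\cD_0$. Lemma \ref{lem:init} therefore gives $\bE_{\varrho_N}d(\mu_Z,f_0)\le C\eta$. By Theorem \ref{thm:vlasov}, Jensen's inequality and Proposition \ref{prp:HFV},
\[
d(m_\gamma,f_t)+d(m_\omega,f_t)\le L\eta .
\]

{\it Upper bound on the entropy.} Let $\gamma'$ be $\gamma$ or $\bar\gamma$, and let $\chi_\ell$ be a smooth mollifier at the scale $\ell=\eta^{1/2}$. By duality and \eqref{eq:transl},
\[
\|m_{\gamma'}*\chi_\ell-f_t\|_{L^1}\le C\ell^{-1}d(m_{\gamma'},f_t)+\|f_t*\chi_\ell-f_t\|_{L^1}\le L\eta^{1/2}.
\]
We apply Jensen's inequality twice, then Lemma \ref{lem:cont} and \eqref{eq:wehrl}. This gives
\begin{equation}\label{eq:up}
\tr s(\gamma')\le N\int s(m_{\gamma'})\,dz\le N\int s(m_{\gamma'}*\chi_\ell)\,dz\le\tr s(\omega_N)+NL\eta^{1/2}.
\end{equation}

{\it Lower bound on the entropy.} The Hartree-Fock flow gives $\tr s(\omega)=\tr s(\omega_N)$. The many-body flow conserves the von Neumann entropy. By the definition of $\cD_0$ and Lemma \ref{lem:cont},
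\begin{equation}\label{eq:low}
\tr s(\gamma)\ge S(\varrho_{N,t})=S(\varrho_N)\ge\tr s(\gamma_N)-N\cD_0\ge\tr s(\omega_N)-NL\eta .
\end{equation}
Together, \eqref{eq:up} and \eqref{eq:low} imply
\begin{equation}\label{eq:two}
S(\varrho_{N,t}\|G_\gamma)\le NL\eta^{1/2},\qquad2\tr s(\bar\gamma)-\tr s(\gamma)-\tr s(\omega)\le NL\eta^{1/2}.
\end{equation}

{\it Strict concavity.} For $a\in[0,1]$ and $b\in(0,1)$,
\[
s(b)+s'(b)(a-b)-s(a)\ge a\log(a/b)-a+b\ge(\sqrt a-\sqrt b)^2 .
\]
Let $\varphi$ be a normalized eigenvector of $\bar\gamma$ with eigenvalue $b\in(0,1)$. We integrate this inequality against the spectral measures of $\gamma$ and of $\omega$ in the vector $\varphi$, and add the results. The terms containing $s'(b)$ cancel, and we get
\[
\big\langle\varphi,\big(2s(\bar\gamma)-s(\gamma)-s(\omega)\big)\varphi\big\rangle\ge\|(\sqrt\gamma-\sqrt{\bar\gamma})\varphi\|^2+\|(\sqrt\omega-\sqrt{\bar\gamma})\varphi\|^2\ge\tfrac12\|(\sqrt\gamma-\sqrt\omega)\varphi\|^2 .
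\]
If $b\in\{0,1\}$, then $\gamma\varphi=\omega\varphi=b\varphi$ and all terms vanish. Summing over an eigenbasis and using \eqref{eq:two}, we find $\hs{\sqrt\gamma-\sqrt\omega}^2\le NL\eta^{1/2}$. Hence
\[
\tn{\gamma-\omega}\le\hs{\sqrt\gamma-\sqrt\omega}\,\hs{\sqrt\gamma+\sqrt\omega}\le NL\eta^{1/4}.
\]
Thus $\cD(\varrho_{N,t},\omega_{N,t})\le L\eta^{1/4}\le C\eta^{2\beta}$, which is \eqref{eq:main}.
\end{proof}

The remaining proof is static. It combines the quantum version of Marton's argument from \cite{DMTL} with a bound on odd operators by anticommutators, of the kind used in \cite{Chr}.

\begin{proof}[Proof of Theorem \ref{thm:k}]
Write $\varrho=\varrho_{N,t}$, $\gamma=\gamma_{N,t}$ and $\cD=\cD(\varrho_{N,t},\omega_{N,t})$. We may assume $0<\cD\le1$. Since $\tn{\gamma^{\wedge k}-\omega_{N,t}^{\wedge k}}\le CN^k\cD$, it suffices to compare $\gamma^{(k)}$ with $\gamma^{\wedge k}$.

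{\it Reduction to finitely many modes.} Let $\varphi_i$ be the eigenvectors of $\gamma$, ordered by decreasing eigenvalue $\lambda_i$. Let $R\ge1$ and $M=\lceil RN\rceil$. Let $\Theta$ be the $k$-th tensor power of the projection onto $\varphi_1,\dots,\varphi_M$, and let $\cN_>$ count the particles orthogonal to these vectors. By \eqref{eq:kyfan}, $\tr\cN_>\varrho\le CNR^{-1/3}$. Hence
\[
\tr(1-\Theta)\gamma^{(k)}\le\tr\cN_>\cN^{k-1}\varrho\le(\tr\cN_>\varrho)^{1/2}(\tr\cN^{2k-1}\varrho)^{1/2}\le CN^kR^{-1/6}.
\]
The Cauchy-Schwarz inequality gives
\begin{equation}\label{eq:tail}
\tn{\gamma^{(k)}-\Theta\gamma^{(k)}\Theta}\le CN^kR^{-1/12}.
\end{equation}
The same argument applies to $G_\gamma$, so \eqref{eq:tail} also holds for $\gamma^{\wedge k}$.

{\it A commutator bound.} We now work in the Fock space over $\varphi_1,\dots,\varphi_M$, with $a_i=a(\varphi_i)$. For $B:(\mathbb C^M)^{\otimes l'}\to(\mathbb C^M)^{\otimes l}$, let
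\[
\cW(B)=\sum B_{i_1\dots i_l;\,j_1\dots j_{l'}}\,a^*_{i_1}\cdots a^*_{i_l}a_{j_{l'}}\cdots a_{j_1}.
\]
Since $\cN\le M$, we have $\|\cW(B)\|\le M^{(l+l')/2}\|B\|$.

Let $O$ be self-adjoint on $(\mathbb C^M)^{\otimes k}$ with $\|O\|\le1$, and let $\cO=\cW(O)$. Then $Y=[a_i,\cO]$ equals $\cW(B)$ with $l=k-1$, $l'=k$ and $\|B\|\le k$. We put $Y^*Y+YY^*$ in normal order. The terms without contractions cancel, because $Y$ has odd degree. Every other term has degree at most $4k-4$. Its kernel is a composition of $B\otimes1$, $B^*\otimes1$ and permutations, and so has norm at most $k^2$. Therefore
\begin{equation}\label{eq:lip}
\|[a_i,\cO]\|^2\le\|Y^*Y+YY^*\|\le CM^{2k-2}.
\end{equation}

{\it Comparison mode by mode.} By the Jordan-Wigner transformation, we identify the algebra generated by $a_1,\dots,a_i$ with the operators on the first $i$ factors of $(\mathbb C^2)^{\otimes M}$. Let $\varrho_i$ be the restriction of $\varrho$ to this algebra. The restriction of $G_\gamma$ to all $M$ modes is $G=G_1\otimes\dots\otimes G_M$, with $G_i=\operatorname{diag}(1-\lambda_i,\lambda_i)$. Put $D_i=\varrho_i-\varrho_{i-1}\otimes G_i$. Pinsker's inequality, the chain rule and monotonicity give
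\[
\frac12\sum_i\tn{D_i}^2\le\sum_iS(\varrho_i\|\varrho_{i-1}\otimes G_i)=S(\varrho_M\|G)\le N\cD .
\]
Let $\cO_i$ be the partial expectation of $\cO$ in the state $G_{i+1}\otimes\dots\otimes G_M$. Then $\tr(\varrho_M-G)\cO=\sum_i\tr D_i\cO_i$.

The operator $\cO_i$ is self-adjoint, inherits the bound \eqref{eq:lip}, and commutes with the parity of the first $i$ modes. Its commutators with the Pauli matrices of the $i$-th factor thus have norm at most $CM^{k-1}$. Averaging $\cO_i$ over conjugations by these matrices and the identity changes it by at most $CM^{k-1}$. The average acts trivially on the $i$-th factor, so its trace against $D_i$ vanishes. We conclude that
\[
|\tr(\varrho_M-G)\cO|\le CM^{k-1}\sum_i\tn{D_i}\le CM^{k-1}\sqrt{MN\cD}.
\]
The supremum over $O$ gives $\tn{\Theta(\gamma^{(k)}-\gamma^{\wedge k})\Theta}\le CN^kR^{k-1/2}\cD^{1/2}$. Combining this with \eqref{eq:tail} and choosing $R=\cD^{-1/(2k)}$ proves the theorem.
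\end{proof}

\appendix

\section{Moment bounds and initial data}\label{app:data}

\begin{lem}\label{lem:moments}
Under the assumptions of Theorem \ref{thm:main}, the bound \eqref{eq:momt} holds.
\end{lem}

\begin{proof}
We follow \cite{LL}. For $n\ge2$,
\[
\frac12\sum_j\hp_j^2-\frac{|\kappa|}N\sum_{i<j}\frac1{|x_i-x_j|}=\frac1{2(n-1)}\sum_k\sum_{j\ne k}\Big(\hp_j^2-\frac{|\kappa|(n-1)}{N|x_j-x_k|}\Big).
\]
For fixed $x_k$, the inner sum describes $n-1$ fermions in a hydrogenic potential. Filling the lowest levels bounds it below by $-C(n/N)^2\eps^{-2}n^{1/3}=-CN(n/N)^{7/3}$. Hence
\[
\pm\big(\cH_N-d\Gamma(\hp^2)\big)\le\tfrac12d\Gamma(\hp^2)+CN(\cN/N)^{7/3}.
\]
Conservation of the energy and of $\cN$, together with \eqref{eq:mom}, gives $\tr\hp^2\gamma_{N,t}\le CN$. For $\omega_{N,t}$ we apply the same inequality in the state $G_{\omega_{N,t}}$, in which $\cN^3$ has expectation at most $CN^3$.

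In both evolutions the interaction terms do not change the spatial density. For $\gamma_t=\gamma_{N,t}$ or $\omega_{N,t}$, the usual virial computation therefore gives
\[
\frac d{dt}\tr|x|^2\gamma_t\le4\big(\tr|x|^2\gamma_t\big)^{1/2}\big(\tr\hp^2\gamma_t\big)^{1/2},
\]
which completes the proof.
\end{proof}

In \cite{BJPSS}, the initial state $\varrho_N$ is the restriction to the left factor of a unit vector $R_{\nu_N}\xi_N\in\cF(\h\oplus\h)\simeq\cF\otimes\cF$. Here $R_{\nu_N}$ is the Araki-Wyss Bogoliubov transformation, for which
\[
R_{\nu_N}^*a_l(f)R_{\nu_N}=a_l\big(\sqrt{1-\omega_N}f\big)-a_r^*\big(\overline{\sqrt{\omega_N}f}\big).
\]
The next lemma shows that these states are close to $G_{\omega_N}$ in the sense of \eqref{eq:D}, provided the excitations have polynomially bounded energy.

\begin{lem}
Let $N\ge2$ and $\mathfrak n=\langle\xi_N,\cN\xi_N\rangle$. If $\langle\xi_N,d\Gamma(h_0\oplus h_0)\xi_N\rangle\le N^A$ and \eqref{eq:mom} holds, then
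\[
\cD(\varrho_N,\omega_N)\le C\sqrt{\mathfrak n/N}+C(\mathfrak n+1)\frac{\log N}N .
\]
\end{lem}

\begin{proof}
The expansion of $\gamma_N-\omega_N$ in \cite[Section 5]{BJPSS} has two terms of type $a^*a$, and two pair terms with kernel $\sqrt{\omega_N}\,O\sqrt{1-\omega_N}$ or its adjoint, when tested against an observable $O$. It gives $\tn{\gamma_N-\omega_N}\le2\mathfrak n+2\sqrt{N\mathfrak n}$.

Let $K=(3A+1)\log N+N^{-A}h_0$, and let $G$ be the state proportional to $e^{-d\Gamma(K\oplus K)}$. Then
\[
S\big(|\xi_N\rangle\langle\xi_N|\,\big\|\,G\big)=\langle\xi_N,d\Gamma(K\oplus K)\xi_N\rangle+2\tr\log(1+e^{-K})\le C\mathfrak n\log N+C .
\]
The state $G$ has no pairing and no correlations between left and right. The left restriction of $R_{\nu_N}GR_{\nu_N}^*$ is therefore of the form $G_{\omega'}$. By monotonicity, $S(\varrho_N\|G_{\omega'})$ obeys the same bound. Finally, $S(\varrho_N\|G_{\gamma_N})\le S(\varrho_N\|G_{\omega'})$, because $\log G_{\omega'}$ has the same expectation in $\varrho_N$ and in $G_{\gamma_N}$.
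\end{proof}

\section{Other potentials}

Let $0<a\le1$ and
\[
V=\int_0^\infty\varphi(\tau)\,v_\tau\,d\tau,\qquad|\varphi(\tau)|\le A(1+\tau)^{1-a},
\]
with $\varphi$ real. This class contains $\pm|x|^{-a}$ and the Yukawa potential. Theorems \ref{thm:main}--\ref{thm:vlasov} remain true for it on every interval $[0,T]$ on which the relevant solution of \eqref{eq:VP} has a bounded field. The constants then depend also on $a$ and on this bound. The condition replaces the theorem of Lions and Perthame. It always holds on an interval independent of $N$, since $\|E_t\|_\infty\le C(1+\|\rho_{f_t}\|_\infty)$ and $\|\rho_{f_t}\|_\infty\le C(1+\int_0^t\|E_{t'}\|_\infty dt')^3$.

The proofs change as follows. In \eqref{eq:rep} and \eqref{eq:J}, the constant $2\kappa/\pi$ is replaced by $\varphi(\tau)$. All integrals over $\tau$ still converge, and the bound $C\sigma|y|^{-3}$ in Lemma \ref{lem:pair} becomes $C\sigma(|y|^{-3}+|y|^{-2})$. The pointwise bounds in \eqref{eq:Fr} acquire an additive constant. This is harmless in Lemmas \ref{lem:stab} and \ref{lem:reg}, where all measures have bounded mass. Finally, $|V(x)|\le C(|x|^{-1}+1)$, which suffices for Lemma \ref{lem:moments} and for the well-posedness of \eqref{eq:HF}.

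\end{document}
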